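\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}

\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\R{{\mathbb R}}
\newcommand\eps{\varepsilon}

\begin{document}
\title[Two-relator hyperbolic Kazhdan groups]{Two-relator hyperbolic groups\\
  and Kazhdan's property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An infinite group with Kazhdan's property (T) needs at least two defining
relations. We show that this bound is attained by hyperbolic groups. The
examples have two generators and two relations, and act on non-positively
curved triangle complexes whose vertex groups are metacyclic. Property (T)
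comes from an estimate for Gauss periods, and hyperbolicity from a congruence
which prevents the triangles from forming a flat plane. For any given
$s\geq2$, some of these groups also have the fixed point property for affine
isometric actions on $L^s$-spaces. It follows that the examples fall into
infinitely many quasi-isometry classes.
\end{abstract}
\maketitle

\section{Kazhdan groups with few relations}
Let $G$ be a group with a finite generating set $S$. A unitary representation
of $G$ has \emph{almost invariant vectors} if $\max_{g\in S}\|gv-v\|$ takes
arbitrarily small values on unit vectors $v$. The group has \emph{property
(T)}, or is a \emph{Kazhdan group}, if every such representation has a
non-zero invariant vector. This property is unaffected by passing to or from a
subgroup of finite index or a quotient by a finite normal subgroup, and it
forces $G/[G,G]$ to be finite; see~\cite[Chapter~1]{BHV}. So every finite
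presentation of an infinite Kazhdan group has
\begin{itemize}
\item[1.] at least two generators;
\item[2.] at least as many relations as generators.
\end{itemize}
In particular it has at least two relations.

Infinite hyperbolic Kazhdan groups are plentiful, as random constructions
show~\cite{Zuk}, but the usual criteria for property (T) work best when there
are many relations, while those for hyperbolicity work best when there are
few. This raises the problem of finding the least number of relations that
such a group can have. Caprace~\cite{Cap} gave an example with sixteen.
Lubotzky, Manning and Wilton~\cite{LMW} obtained examples from triangles of
finite groups with cyclic edge groups, and with groups of this kind Caprace,
Conder, Kaluba and Witzel~\cite{CCKW} brought the number down to four. To our
knowledge no smaller number has been reached, so that the minimum could be
two, three or four. Macmanus and Vankov~\cite{MV} have recently shown that a
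two-relator group can contain every finitely presented group; but a group
which does so is not hyperbolic, and theirs maps onto $\Z$.

We prove that the minimum is two: \emph{there are infinite hyperbolic groups
with property (T) which have two generators and two relations}
(Corollary~\ref{cor:main}). Section~\ref{sec:family} introduces a family of
two-relator groups and reduces their hyperbolicity and property (T) to
additive properties of a subgroup of $\F_p^\times$.
Section~\ref{sec:primes} shows that subgroups with these properties exist.

\section{A family of two-relator groups acting on triangle complexes}
\label{sec:family}

We write $x^y=y^{-1}xy$. Let $m$ be an odd prime and let $p\equiv1\pmod m$ be
a prime. Choose integers $r,k\geq2$ such that $r$ has multiplicative order $m$
modulo $p$ and $k$ is prime to $m$. Our groups are
\[ G=G(m,p,r,k)=\langle\, b,t \mid a^b=a^r,\ t^3=a^p\,\rangle, \]
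where $a$ is an abbreviation for the word $b^{-k}t^{-1}bt$.

Let $H=\langle r\rangle$ be the subgroup of order $m$ in $\F_p^\times$. It is
called a \emph{$B_n$-set} if an equality $h_1+\dots+h_n=h_1'+\dots+h_n'$
between elements of $H$, not necessarily distinct, holds only when the two
sides agree up to the order of their terms. A $B_3$-set is also a $B_2$-set.
With $e_p(x)=\exp(2\pi ix/p)$, put
\[ \eps=\eps(H)=\max_{\xi\in\F_p^\times}\ \frac1m
   \Bigl|\sum_{h\in H}e_p(\xi h)\Bigr|. \]

\begin{theorem}\label{thm:1}
The group $G$ has the following properties.
\begin{itemize}
\item[(i)] If $H$ is a $B_2$-set, then $G$ is infinite.
\item[(ii)] If $H$ is a $B_3$-set and $-k^3$ is a primitive root modulo $m$,
  then $G$ is hyperbolic.
\item[(iii)] If $\eps<1/2$, then $G$ has property (T).
\item[(iv)] If $2\leq s<\infty$ and $\eps\leq10^{-s}$, then every affine
  isometric action of $G$ on a closed subspace of a real $L^s$-space has a
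  fixed point.
\end{itemize}
\end{theorem}

The proof rests on five lemmas. Most of the work takes place in the more
symmetric group
\[ \Delta=\langle\, b_0,b_1,b_2 \mid b_i^m,\ a_i^p,\ a_i^{b_i}=a_i^r\quad
   (i\in\Z/3)\,\rangle,\qquad a_i=b_i^{-k}b_{i+1}, \]
on which $\Z/3$ acts by $b_i\mapsto b_{i+1}$.

\begin{lemma}\label{lem:kernel}
There is a finite normal subgroup $K$ of $G$ with
$G/K\cong\Delta\rtimes\Z/3$.
\end{lemma}
\begin{proof}
The element $z=t^3=a^p$ commutes with $t$ and $a$, and $z^b=z^r$. Conjugating
$z$ by the two sides of the identity $t^{-1}bt=b^ka$ gives $z^r=z^{r^k}$. As
$r,k\geq2$, the order of $z$ is finite. The inclusion
$\langle z\rangle^b\leq\langle z\rangle$ is therefore an equality, and
$\langle z\rangle$ is normal in $G$.

Now work in $G/\langle z\rangle$, where $t^3=a^p=1$, and put $w=b^m$. Since
$r^k$ has order $m$ modulo $p$, we have
\[ w^t=(b^ka)^m=b^{km}a^{1+r^k+\dots+r^{k(m-1)}}=w^k. \]
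Hence $w=w^{t^3}=w^{k^3}$, and $w$ has finite order. It follows that
$\langle w\rangle$ is normalized by $t$, as well as by $b$. Its preimage $K$
in $G$ is finite and normal, and
\[ G/K=\langle\, b,t\mid t^3,\ b^m,\ a^p,\ a^b=a^r\,\rangle. \]
On introducing the generators $b_i=b^{t^i}$ this becomes a presentation of
$\Delta\rtimes\Z/3$.
\end{proof}

Each pair of generators of $\Delta$ satisfies the relations of the Frobenius
group
\[ X=\langle\,\alpha,\beta\mid \alpha^p,\ \beta^m,\
   \alpha^\beta=\alpha^r\,\rangle \]
of order $mp$, written on the generators $\beta$ and $\gamma=\beta^k\alpha$.
We let $X$ act faithfully on the right of $\F_p$ by
\[ \alpha\colon x\mapsto x+1-r^k,\qquad \beta\colon x\mapsto rx,\qquad
   \text{so that}\quad\gamma\colon x\mapsto r^k(x-1)+1. \]
Then $\langle\beta\rangle$ and $\langle\gamma\rangle$ are the stabilizers of
$0$ and $1$. They have order $m$ and intersect trivially. We need to know the
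short relations between them.

\begin{lemma}\label{lem:hexagon}
Suppose that $\beta^{n_1}\gamma^{n_2}\cdots
\beta^{n_{2\ell-1}}\gamma^{n_{2\ell}}=1$ in $X$, with $\ell\geq1$ and
$n_j\in\F_m^\times$. If $H$ is a $B_2$-set then $\ell\geq3$. If $H$ is a
$B_3$-set and $\ell=3$, then
\[ n_1=kn_4,\qquad n_3=kn_6,\qquad n_5=kn_2,\qquad n_2+n_4+n_6=0. \]
\end{lemma}
\begin{proof}
Put $c_j=n_j$ for odd $j$ and $c_j=kn_j$ for even $j$, and let
\[ h_j=r^{c_{j+1}+\dots+c_{2\ell}}\in H\qquad(0\leq j\leq2\ell). \]
The $j$-th factor of the product is the map $x\mapsto r^{c_j}x$ if $j$ is odd,
and $x\mapsto r^{c_j}x+1-r^{c_j}$ if $j$ is even. Since
$(1-r^{c_j})h_j=h_j-h_{j-1}$, the product is the map
\[ x\mapsto h_0x+\sum_{j\text{ even}}(h_j-h_{j-1}). \]
The relation thus says that $h_0=1=h_{2\ell}$ and
\[ h_1+h_3+\dots+h_{2\ell-1}=h_2+h_4+\dots+h_{2\ell}. \]
Moreover $h_{j-1}/h_j=r^{c_j}\neq1$, so neighbours in the cyclic sequence
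$h_1,\dots,h_{2\ell}$ are different.

If $H$ is a $B_2$-set and $\ell\leq2$, then $h_1$ equals a term with even
index, and all such terms are its neighbours. This is a contradiction. If $H$
is a $B_3$-set and $\ell=3$, the same reasoning gives $h_1=h_4$, $h_3=h_6$ and
$h_5=h_2$. Therefore $c_{j+3}=c_j$ for $j=1,2,3$, and
$c_2+c_4+c_6=c_1+c_2+c_3=0$. These are the stated equations.
\end{proof}

The group $\Delta$ is the colimit of a triangle of groups. The face group is
trivial, the edge groups are cyclic groups $C_i=\langle b_i\rangle$ of order
$m$, and the vertex groups are copies $X_i$ of $X$ in which $b_i$ and
$b_{i+1}$ stand for $\beta$ and $\gamma$. Let $\Gamma$ be the bipartite graph
with vertex set $X/\langle\beta\rangle\sqcup X/\langle\gamma\rangle$, with one
edge joining $g\langle\beta\rangle$ to $g\langle\gamma\rangle$ for each
$g\in X$.

We recall what the theorem of Gersten and Stallings on non-positively curved
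triangles of groups says in this situation; see~\cite{Sta}
and~\cite[Theorem~II.12.28]{BH}. If $\Gamma$ has girth at least $6$, then the
$X_i$ embed in $\Delta$, and $\Delta$ acts on a CAT(0) complex $Y$ built from
Euclidean equilateral triangles of side $1$, with one triangle $\sigma$ as a
strict fundamental domain. The triangles $g\sigma$ correspond bijectively to
the elements $g\in\Delta$. For each $i$, the triangle $g\sigma$ has one vertex
\emph{of type $i$}, corresponding to the coset $gX_i$, and one edge \emph{of
type $i$}, corresponding to $gC_i$. An edge of type $i$ joins vertices of
types $i-1$ and $i$. The link of every vertex is $\Gamma$, so $Y$ is locally
finite and the action is proper and cocompact.

\begin{lemma}\label{lem:infinite}
If $H$ is a $B_2$-set, then $\Gamma$ has girth at least $6$ and $\Delta$ is
infinite.
\end{lemma}
\begin{proof}
A cycle of length $2\ell$ in $\Gamma$ gives a relation as in
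Lemma~\ref{lem:hexagon}, so $\ell\geq3$. The complex $Y$ is then contractible.
If $\Delta$ were finite, computing the Euler characteristic of $Y$ would give
\[ 1=|\Delta|\Bigl(\frac3{mp}-\frac3m+1\Bigr)\geq\frac{3|\Delta|}{mp}\geq3.
   \qedhere \]
\end{proof}

The links of $Y$ do contain hexagons, so curvature alone does not show that
$\Delta$ is hyperbolic. This is where the exponent $k$ is used: it prevents
the flat discs around the vertices from fitting together into a plane.

\begin{lemma}\label{lem:flat}
If $H$ is a $B_3$-set and $-k^3$ is a primitive root modulo $m$, then $Y$
contains no isometrically embedded Euclidean plane.
\end{lemma}
\begin{proof}
Suppose that $\Pi\subset Y$ is such a plane. It is closed in $Y$, and by
invariance of domain it meets the interior of each triangle in an open subset.
So it contains every triangle whose interior it meets. The union of these
triangles is closed, and it is dense in $\Pi$ because no open subset of a
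plane embeds in a graph. Thus $\Pi$ is a subcomplex. Each triangle is
isometrically embedded in $Y$, as the projection $Y\to\sigma$ does not
increase distances. Hence $\Pi$ is the standard tiling of the plane by
equilateral triangles.

Orient each edge of type $i$ towards its vertex of type $i$. The boundary of
every triangle is then a directed cycle. Two adjacent triangles of $\Pi$
consequently have the same three edge vectors, so there are vectors
$u_1,u_2,u_3$ with sum zero such that the edges leaving any vertex $v$ of
$\Pi$ end at $v+u_1$, $v+u_2$ and $v+u_3$.

Colour the triangles of $\Pi$ black and white, with adjacent triangles
receiving different colours. If an edge $e$ of type $i$ separates the black
triangle $g\sigma$ from the white triangle $g'\sigma$, define its label
$d(e)\in\F_m^\times$ by $g'=gb_i^{d(e)}$.

Consider a vertex of $\Pi$ of type $i$, and number its edges $e_1,\dots,e_6$
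in cyclic order, starting with an incoming edge. The edges with odd index are
incoming and have type $i$; those with even index are outgoing and have type
$i+1$. Walking once around the vertex gives a relation
\[ b_i^{n_1}b_{i+1}^{n_2}b_i^{n_3}b_{i+1}^{n_4}b_i^{n_5}b_{i+1}^{n_6}=1 \]
in $X_i$. Since the colours alternate, $n_j=\pm(-1)^jd(e_j)$ with a sign which
does not depend on $j$. Put $\lambda=-1/k\in\F_m^\times$. By
Lemma~\ref{lem:hexagon}, the labels of the three outgoing edges have sum zero,
and the label of each outgoing edge is $\lambda$ times the label of the
incoming edge opposite to it.

Let $f_j(v)$ be the label of the edge from $v$ to $v+u_j$, and let $S_j$ be
the shift operator $(S_jf)(v)=f(v+u_j)$. The $S_j$ commute and $S_1S_2S_3=1$.
We have found three nowhere vanishing $\F_m$-valued functions on the vertices
of $\Pi$ such that
\begin{equation}\label{eq:system}
 f_1+f_2+f_3=0,\qquad S_jf_j=\lambda f_j\quad(j=1,2,3).
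\end{equation}
We show that this is impossible. By hypothesis $\lambda^3$ generates
$\F_m^\times$; in particular $\lambda^3\neq1$.

The equation for $f_3$ can be written $f_3=\lambda S_1S_2f_3$. Substituting
$f_3=-f_1-f_2$ turns it into
\[ f_2-\lambda^2S_1f_2=\lambda^2S_2f_1-f_1. \]
The operator $S_1-\lambda$ annihilates the right-hand side, so
$(S_1-\lambda)(S_1-\lambda^{-2})f_2=0$. Fix a vertex $v$. As
$\lambda\neq\lambda^{-2}$, there are $A,B,C\in\F_m$, with $C\neq0$, such that
for all $n\in\Z$
\begin{align*}
 f_1(v+nu_1)&=C\lambda^n,\\
 f_2(v+nu_1)&=\lambda^{-2n}\bigl(A\lambda^{3n}+B\bigr),\\
 f_3(v+nu_1)&=-\lambda^{-2n}\bigl((A+C)\lambda^{3n}+B\bigr).
\end{align*}
At least one of $A$ and $A+C$ is non-zero, and $\lambda^{3n}$ runs through all
of $\F_m^\times$. If $B$ were non-zero, then $f_2$ or $f_3$ would therefore
vanish somewhere. So $B=0$, and since $v$ was arbitrary,
$S_1f_2=\lambda f_2$. The system~\eqref{eq:system} is symmetric in the three
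indices, so also $S_3f_2=\lambda f_2$. But now
$f_2=S_1S_2S_3f_2=\lambda^3f_2$, a contradiction.
\end{proof}

Our last lemma concerns the representations of $X$. For a finite group $F$
let $P_F$ denote the operation of averaging over $F$. It is defined for any
linear or affine action of $F$. Put $P=P_{\langle\beta\rangle}$ and
$P'=P_{\langle\gamma\rangle}$.

\begin{lemma}\label{lem:angle}
\begin{itemize}
\item[(a)] In every unitary representation of $X$, the operator $T=2-P-P'$
  satisfies $T^2\geq(1-\eps)T$.
\item[(b)] Let $2\leq s<\infty$. In every representation of $X$ by linear
  isometries of a closed subspace of an $L^s$-space, the operators $PP'-P_X$
  and $P'P-P_X$ have norm at most $2\eps^{2/s}$.
\end{itemize}
\end{lemma}
\begin{proof}
There are $m$ one-dimensional representations of $X/\langle\alpha\rangle$. In
these $P=P'=P_X$, so $T$ is $0$ or $2$. Next, for $\xi\in\F_p^\times$, let
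$V_\xi$ be the space of functions on $\F_p$ with orthonormal basis
$x\mapsto e_p(\xi hx)$, $h\in H$. The group $\langle\alpha\rangle$ acts on the
corresponding $m$ lines by distinct characters, and each of
$\langle\beta\rangle$ and $\langle\gamma\rangle$ permutes the lines regularly.
So the $V_\xi$, for $\xi\in\F_p^\times/H$, are irreducible and pairwise
non-isomorphic. As $m+\frac{p-1}m\cdot m^2=|X|$, there are no other
irreducible representations.

On $V_\xi$ we have $P_X=0$, while $P$ and $P'$ are the orthogonal projections
onto the lines spanned by the unit vectors
\[ \frac1{\sqrt m}\sum_{h\in H}e_p(\xi hx)\qquad\text{and}\qquad
   \frac1{\sqrt m}\sum_{h\in H}e_p\bigl(\xi h(x-1)\bigr). \]
The inner product of these vectors has absolute value $\theta\leq\eps$. Hence
$\|PP'\|=\|P'P\|=\theta$, and the eigenvalues of $T$ are $1-\theta$,
$1+\theta$ and $2$. This proves~(a).

Let $\kappa$ be either of the elements $PP'-P_X$ and $P'P-P_X$ of $\R[X]$. We
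have just seen that $\kappa$ has norm at most $\eps$ in the regular
representation on $\ell^2(X)$, and it has norm at most $2$ on
$\ell^\infty(X)$. By the Riesz--Thorin theorem its norm on $\ell^s(X)$ is at
most $2\eps^{2/s}$. By Fubini's theorem the same bound holds on
$\ell^s(X;L^s)$. Finally, if $X$ acts by linear isometries on $V\subset L^s$,
then $v\mapsto|X|^{-1/s}(g^{-1}v)_{g\in X}$ is an equivariant isometric
embedding of $V$ in $\ell^s(X;L^s)$. This proves~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
(i) This follows from Lemmas~\ref{lem:kernel} and~\ref{lem:infinite}.

(ii) A proper cocompact CAT(0) space is hyperbolic if it contains no
isometrically embedded Euclidean plane~\cite[Theorem~III.H.1.5]{BH}. So $Y$ is
hyperbolic by Lemma~\ref{lem:flat}. The group $\Delta$ is quasi-isometric to
$Y$, and $G$ is quasi-isometric to $\Delta$ by Lemma~\ref{lem:kernel}.

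(iii) By Lemma~\ref{lem:kernel} it is enough to show that $\Delta$ has
property (T). In a unitary representation of $\Delta$ consider the orthogonal
projections $Q_i=1-P_{C_i}$ and their sum $L=Q_0+Q_1+Q_2$. The kernel of $L$
consists of the invariant vectors. Lemma~\ref{lem:angle}(a), applied to each
$X_i$, gives
\[ L^2+L=\sum_{i}(Q_i+Q_{i+1})^2\geq(1-\eps)\sum_i(Q_i+Q_{i+1})=2(1-\eps)L. \]
Thus $L^2\geq(1-2\eps)L$. If there is no non-zero invariant vector, it follows
that $\sum_i\|v-P_{C_i}v\|^2\geq1-2\eps>0$ for every unit vector $v$. So there
are no almost invariant vectors either.

(iv) The points fixed by $K$ form a non-empty closed affine subspace $V$, on
which $\Delta\rtimes\Z/3$ acts. It suffices to find a point of $V$ fixed by
$\Delta$, since we can then average it over $\Z/3$. Put
$\delta=1/50\geq2\eps^{2/s}$, and for $v\in V$ write
\[ P_i=P_{C_i},\qquad d_i(v)=\|v-P_iv\|,\qquad D(v)=d_0(v)+d_1(v)+d_2(v). \]
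The maps $P_i$ do not increase distances.

Let $i\neq j$, and let $o$ be the average of $v$ over the finite group
$\langle C_i,C_j\rangle$. With $o$ as origin this group acts linearly, so by
Lemma~\ref{lem:angle}(b) both $P_iP_jv$ and $P_jP_iv$ lie within
$\delta\|v-o\|$ of $o$. Consequently
\[ \|v-o\|\leq\|v-P_iv\|+\|P_iv-P_iP_jv\|+\delta\|v-o\|
   \leq D(v)+\delta\|v-o\|, \]
whence $\|v-o\|\leq2D(v)$, and
\[ d_j(P_iv)\leq\|P_iv-P_iP_jv\|+\|P_iP_jv-P_jP_iv\|
   \leq d_j(v)+4\delta D(v). \]
Now choose $i$ with $d_i(v)\geq D(v)/3$ and put $v'=P_iv$. Then
$\|v'-v\|\leq D(v)$, and as $d_i(v')=0$,
\[ D(v')\leq\bigl(\tfrac23+8\delta\bigr)D(v)\leq\tfrac56D(v). \]
Repeating this step produces a Cauchy sequence in $V$. At its limit $D$
vanishes, so the limit is fixed by $C_0$, $C_1$ and $C_2$, and hence by
$\Delta$.
\end{proof}

\begin{remark}
Several ingredients of the proof have been used before. Saving a relation by
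equating two powers, in place of setting each equal to $1$, is a familiar
device for finite groups; see for instance~\cite{CR} and~\cite[Lemma~2.1]{BB},
where the common power is central. In Lemma~\ref{lem:kernel} we only need it
to generate a finite normal subgroup. Adjoining an automorphism of order $3$
to shorten the presentation of a triangle of groups is done in~\cite{CCKW}.
Part~(iii) is an instance of the angle criterion of Dymara and
Januszkiewicz~\cite{DJ}, in the sharp form due to Ershov and
Jaikin-Zapirain~\cite{EJ}, and part~(iv) follows Oppenheim's extension of that
criterion to Banach spaces~\cite{Opp}. We have included the arguments because
they are short for three subgroups.

The hyperbolic Kazhdan groups of~\cite{LMW} and~\cite{CCKW} are hyperbolic
because some link has girth greater than $6$. Lemma~\ref{lem:flat} removes the
need for this, and so allows vertex groups which are metacyclic and cost very
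few relations.
\end{remark}

\section{Subgroups of $\F_p^\times$ and the choice of parameters}
\label{sec:primes}

The two hypotheses on $H$ in Theorem~\ref{thm:1} pull in opposite directions.
For $H$ to be a $B_3$-set the prime $p$ must be large compared with $m$, while
for $\eps$ to be small it must not be too large. We shall meet both with $p$
at most $m^9$, using two results from number theory.

The first is due to Bourgain, Glibichuk and Konyagin~\cite{BGK}. For every
$\eta>0$ there is $\eta'>0$ such that $\eps(H)\leq p^{-\eta'}$ for all
sufficiently large primes $p$ and all subgroups $H\leq\F_p^\times$ with
$|H|\geq p^\eta$.

The second is a weak form of the Bombieri--Vinogradov theorem;
see~\cite[Chapter~28]{Dav}. If $\pi(x;q)$ denotes the number of primes
$p\leq x$ with $p\equiv1\pmod q$, then
\begin{equation}\label{eq:BV}
 \sum_{q\leq x^{1/3}}\Bigl|\pi(x;q)-\frac{\operatorname{li}(x)}{\varphi(q)}
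 \Bigr|=O\Bigl(\frac x{(\log x)^3}\Bigr).
\end{equation}

\begin{proposition}\label{prop:primes}
For every $\eps_0>0$ there are odd primes $m\equiv2\pmod3$ and
$p\equiv1\pmod m$ such that the subgroup $H$ of order $m$ in $\F_p^\times$ is
a $B_3$-set and $\eps(H)\leq\eps_0$.
\end{proposition}
\begin{proof}
Let $m\geq7$ be a prime. Call a prime $p\equiv1\pmod m$ \emph{bad} for $m$ if
$H$ is not a $B_3$-set. We first show that there are fewer than $m^7$ bad
primes. If $p$ is bad, then a generator of $H$ is a root modulo $p$ of a
non-zero polynomial
\[ f=Z^{i_1}+Z^{i_2}+Z^{i_3}-Z^{j_1}-Z^{j_2}-Z^{j_3}\in\Z[Z] \]
with all exponents in $\{0,\dots,m-1\}$. It is also a root of the cyclotomic
polynomial $\Phi_m$, so $p$ divides the resultant $R=\prod_\zeta f(\zeta)$,
where $\zeta$ runs over the primitive complex $m$-th roots of unity. Since
$\deg f\leq\deg\Phi_m$ and $f(1)=0\neq\Phi_m(1)$, the irreducible polynomial
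$\Phi_m$ does not divide $f$. Hence $0<|R|\leq6^{m-1}$, and $R$ has fewer than
$m$ prime divisors greater than $6$. There are at most $m^6$ polynomials $f$,
which gives the bound.

Now let $M$ be large and put $x=M^9$. Let $\mathcal M$ be the set of primes
$m\equiv2\pmod3$ with $M<m\leq2M$. By the prime number theorem for arithmetic
progressions, $\sum_{m\in\mathcal M}1/\varphi(m)\gg1/\log M$. So~\eqref{eq:BV}
gives
\[ \sum_{m\in\mathcal M}\pi(x;m)\gg\frac{M^9}{(\log M)^2}. \]
As $|\mathcal M|\leq M$, some $m\in\mathcal M$ has
$\pi(x;m)\gg M^8/(\log M)^2$. For large $M$ this exceeds $(2M)^7\geq m^7$, so
there is a prime $p\leq M^9<m^9$ with $p\equiv1\pmod m$ which is not bad for
$m$. The theorem of Bourgain, Glibichuk and Konyagin with $\eta=1/9$ now gives
$\eps(H)\leq p^{-\eta'}\leq M^{-\eta'}$, which tends to $0$ as $M\to\infty$.
\end{proof}

\begin{corollary}\label{cor:main}
The least number of relations in a presentation of an infinite hyperbolic
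group with property (T) is two.

More precisely, for every real $s\geq2$ there is an infinite hyperbolic group
with two generators and two relations which has property (T), and all of whose
affine isometric actions on real $L^s$-spaces have a fixed point. As $s$
varies, these groups represent infinitely many quasi-isometry classes.
\end{corollary}
\begin{proof}
Take $m$ and $p$ from Proposition~\ref{prop:primes} with $\eps_0=10^{-s}$.
Choose $r\geq2$ representing a generator of $H$, and $k\geq2$ such that $-k$
is a primitive root modulo $m$. Since $3$ does not divide $m-1$, the cube
$-k^3$ is a primitive root too. All four parts of Theorem~\ref{thm:1} then
apply to $G(m,p,r,k)$. We saw in Section~1 that fewer relations are
impossible.

For the last statement we use a theorem of Bourdon~\cite{Bou}: a
non-elementary hyperbolic group acts properly by affine isometries on an
$\ell^s$-space whenever $s$ is greater than the Ahlfors regular conformal
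dimension of its boundary. An infinite hyperbolic Kazhdan group is
non-elementary, so for the group just constructed this dimension is at least
$s$. The dimension is finite and is a quasi-isometry invariant, and $s$ is
arbitrary.
\end{proof}

\begin{remark}
(i) Let $G$ be one of the groups of Corollary~\ref{cor:main}. Its presentation
complex has Euler characteristic $1$ and finite first homology, so it is
rationally acyclic. The boundary of a regular neighbourhood of this complex in
$\R^5$ is a closed rational homology $4$-sphere with fundamental group $G$.

(ii) The hypotheses of Theorem~\ref{thm:1} can be tested for any given
parameters, so a search for a hyperbolic Kazhdan group in the family will
terminate. We have not carried out this search, and
Proposition~\ref{prop:primes} does not supply a numerical example. If
hyperbolicity is not required, one can take $m=3$ and $p=7$. Then
$H=\{1,2,4\}$ is a $B_2$-set, the Gauss periods are $(-1\pm\sqrt{-7})/2$, and
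$\eps=\sqrt2/3<1/2$. Thus
\[ \langle\, b,t\mid a^b=a^2,\ t^3=a^7\,\rangle,\qquad a=b^{-2}t^{-1}bt, \]
is an infinite Kazhdan group. In this case $Y$ is a building of type
$\tilde A_2$, and $\Delta$ is one of the chamber-transitive groups studied by
Ronan~\cite{Ron}.
\end{remark}

Elements of finite order are used at every stage of our construction, and this
suggests a further problem.

\begin{question}
Is there a non-trivial torsion-free group with property (T) which has a
presentation with equally many generators and relations?
\end{question}

Passing to subgroups of our examples will not produce one. A torsion-free
subgroup of finite index $n$ in $\Delta$ has $n\geq mp$, and acts freely on
$Y$ with a quotient of Euler characteristic $n(1-3/m+3/mp)\geq3$. Its second
Betti number is therefore positive, whereas that of a Kazhdan group with
equally many generators and relations is zero.

\begin{thebibliography}{99}

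\bibitem{BB} L. Bartholdi and M. R. Bush, \emph{Maximal unramified
$3$-extensions of imaginary quadratic fields and
$\operatorname{SL}_2(\Z_3)$}, J. Number Theory \textbf{124} (2007), 159--166.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's
property (T)}, Cambridge University Press, 2008.

\bibitem{BGK} J. Bourgain, A. A. Glibichuk and S. V. Konyagin, \emph{Estimates
for the number of sums and products and for exponential sums in fields of
prime order}, J. London Math. Soc. (2) \textbf{73} (2006), 380--398.

\bibitem{Bou} M. Bourdon, \emph{Cohomologie et actions isom\'etriques propres
sur les espaces $L_p$}, in: Geometry, topology, and dynamics in negative
curvature, London Math. Soc. Lecture Note Ser. \textbf{425}, Cambridge
University Press, 2016, 84--109.

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer, 1999.

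\bibitem{CR} C. M. Campbell and E. F. Robertson, \emph{A deficiency zero
presentation for $\operatorname{SL}(2,p)$}, Bull. London Math. Soc.
\textbf{12} (1980), 17--20.

\bibitem{Cap} P.-E. Caprace, \emph{A sixteen-relator presentation of an
infinite hyperbolic Kazhdan group}, Enseign. Math. \textbf{64} (2018),
265--282.

\bibitem{CCKW} P.-E. Caprace, M. Conder, M. Kaluba and S. Witzel,
\emph{Hyperbolic generalized triangle groups, property (T) and finite simple
quotients}, J. London Math. Soc. (2) \textbf{106} (2022), 3577--3637.

\bibitem{Dav} H. Davenport, \emph{Multiplicative number theory}, third
edition, Springer, 2000.

\bibitem{DJ} J. Dymara and T. Januszkiewicz, \emph{Cohomology of buildings and
their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for
noncommutative universal lattices}, Invent. Math. \textbf{179} (2010),
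303--347.

\bibitem{LMW} A. Lubotzky, J. F. Manning and H. Wilton, \emph{Generalized
triangle groups, expanders, and a question of Agol and Wise}, Comment. Math.
Helv. \textbf{94} (2019), 53--66.

\bibitem{MV} J. P. Macmanus and V. Vankov, \emph{Undecidability in two-relator
presentations and four-manifolds}, preprint, 2026, arXiv:2612.23192.

\bibitem{Opp} I. Oppenheim, \emph{Averaged projections, angles between groups
and strengthening of Banach property (T)}, Math. Ann. \textbf{367} (2017),
623--666.

\bibitem{Ron} M. A. Ronan, \emph{Triangle geometries}, J. Combin. Theory
Ser.~A \textbf{37} (1984), 294--319.

\bibitem{Sta} J. R. Stallings, \emph{Non-positively curved triangles of
groups}, in: Group theory from a geometrical viewpoint (Trieste, 1990), World
Scientific, 1991, 491--503.

\bibitem{Zuk} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete
groups}, Geom. Funct. Anal. \textbf{13} (2003), 643--670.

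\end{thebibliography}

\end{document}
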